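# Uniform sets with superpolynomially few arithmetic progressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ruzsa asked whether a Fourier-uniform subset of $\mathbb Z_N$ of density $\alpha$ must contain at least $\alpha^{C}N^2$ four-term arithmetic progressions, for some constant $C$. We show that it need not. For every $k\ge4$ there are $U^{k-2}$-uniform sets of density $\alpha$ whose $k$-term progression density is at most $\exp(-(\log 1/\alpha)^{4/3-o(1)})$. There are also subsets of $\mathbb Z_p$ of size $p^{1-o(1)}$ that are $U^{k-2}$-uniform with a power saving and contain no nontrivial $k$-term progression. The main step is a colouring of $\{1,\dots,N\}$ with $\exp((\log N)^{3/4+o(1)})$ colours in which every nontrivial $k$-term progression receives at least $k-1$ colours. This proves conjectures of Deng, Tidor and Zhao, and gives a subpolynomial upper bound in a problem of Erdős.

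## 1. Introduction

### Background

Write $k$-AP for a $k$-term arithmetic progression, and call it *nontrivial* if its common difference is nonzero. Answering a question of Green [6, Problem 3.1], Croot [5] showed that the minimum 3-AP density of a subset of $\mathbb Z_p$ of density $\alpha$ converges as the prime $p$ tends to infinity. Candela and Sisask [2] extended this to $k$-APs, and to all systems of finite complexity, using higher-order Fourier analysis. They raised the problem of understanding the limits.

By Behrend's construction [1], the limits for $k$-APs decay faster than any power of $\alpha$. Behrend's sets, however, have large Fourier coefficients. Can higher-order structure cause the same decay in a set with no lower-order bias?

To make this precise, recall the Gowers norms
$$\|f\|_{U^s}^{2^s}=\mathbb E_{x,h_1,\dots,h_s\in\mathbb Z_N}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}f(x+\omega\cdot h),$$
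where $\mathcal C$ is complex conjugation. For $A\subseteq \mathbb Z_N$ let $\Lambda_k(A)=\mathbb E_{x,d}\prod_{i=0}^{k-1}1_A(x+id)$. For prime $N$, if $\|1_A-\alpha\|_{U^{k-1}}$ is small then $\Lambda_k(A)$ is close to $\alpha^k$ [9].

For $k\ge4$, let $\rho_k(\alpha)$ be the infimum of $\liminf\Lambda_k(A_N)$ over all sequences $A_N\subseteq\mathbb Z_N$, with $N\to\infty$ along any sequence of moduli, that satisfy the next weaker condition
$$\|1_{A_N}-\alpha\|_{U^{k-2}}\to0.$$
For $k=4$ this condition is Fourier uniformity. **Ruzsa's question** [6, Problem 3.2] is whether $\rho_4(\alpha)$ decays faster than every power of $\alpha$. The previous results are as follows.

- Gowers conjectured in [9] that $\rho_4(\alpha)\ge\alpha^4$, and disproved this in [10]. His construction, and Wolf's refinement [16], give $\rho_4(\alpha)\le\alpha^{4+c}$ for small $\alpha$, with a small constant $c>0$.
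- Deng, Tidor and Zhao [7] proved $\rho_4(\alpha)=O(\alpha^{4.406})$. They proved the bound $\alpha^{c\log(1/\alpha)}$ for odd $k$, and more generally for one-dimensional patterns that have odd length or are not symmetric. They conjectured superpolynomial decay in the remaining cases, which include all progressions of even length.
- Shi and Dong [15] proved $\rho_4(\alpha)=O_\varepsilon(\alpha^{5-\varepsilon})$, the best previous bound, together with polynomial bounds for all even $k$.

Deng, Tidor and Zhao showed that a positive answer to Ruzsa's question would follow from a colouring conjecture. It states that $[N]=\{1,\dots,N\}$ has an $N^{o(1)}$-colouring in which no nontrivial 4-AP has colour pattern $ABBA$, where $A=B$ is allowed. They achieved this with $O(N^{\log_{22}3})$ colours, and Shi and Dong with $O(N^{1/4})$ colours.

A related problem of Erdős [8] is to estimate the least number $h(N)$ of colours needed to give every nontrivial 4-AP in $[N]$ at least three colours. The best previous upper bound was $h(N)\le N^{1/4+o(1)}$, proved in [15] using an observation of Hunter.

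### Results

**Theorem 1.** *Let $k\ge4$ and let $a_1<\dots<a_k$ be integers. There are constants $c,C,\alpha_0>0$ such that for every prime $p$ and every $0<\alpha\le\alpha_0$ there is a set $A\subseteq\mathbb Z_p$ with*
$$\|1_A-\alpha\|_{U^{k-2}}\le C\,p^{-1/2^{k-2}}\log p \tag{1}$$
*and*
$$\#\{(x,d): d\ne0,\ x+a_id\in A\text{ for all }i\}\le p^2\exp\Big(-c\Big(\frac{\log(1/\alpha)}{\log\log(1/\alpha)}\Big)^{4/3}\Big). \tag{2}$$

Fixing $\alpha$ and letting $p\to\infty$, we obtain for every $k\ge4$
$$\rho_k(\alpha)\le\exp\big(-(\log 1/\alpha)^{4/3-o(1)}\big)\qquad(\alpha\to0).$$
This answers Ruzsa's question and proves Conjectures 1.4, 1.12 and 1.18 of [7]. Since Theorem 1 is uniform in $\alpha$, it also gives progression-free sets.

**Corollary 2.** *For each $k\ge4$ and each large prime $p$ there is a set $A\subseteq\mathbb Z_p$ with no nontrivial $k$-AP such that*
$$|A|\ge p\exp\big(-O_k((\log p)^{3/4}\log\log p)\big),\qquad \big\|1_A-|A|/p\big\|_{U^{k-2}}\le p^{-1/2^{k-2}+o(1)}.$$

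Such a set has asymptotically as many $(k-1)$-APs as a random set of the same density.

Both results come from a colouring theorem. For fixed $k$, call a colouring *almost rainbow* if every nontrivial $k$-AP receives at least $k-1$ colours. Equivalently, every nontrivial $k$-AP contains at most one monochromatic pair.

**Theorem 3.** *For each $k\ge4$ and all large $N$, the interval $[N]$ has an almost rainbow colouring with at most*
$$\exp\big(O_k((\log N)^{3/4}\log\log N)\big)$$
*colours.*

This proves Conjectures 1.6, 1.14 and 1.21 of [7]. One cannot replace $k-1$ by $k$. Any two elements of $[1,N/k]$ lie in a common $k$-AP in $[N]$, so that would require $\lfloor N/k\rfloor$ colours.

The shape of the bound is also correct. In an almost rainbow colouring, each colour class meets $[1,N/k]$ in a set with no nontrivial 3-AP. Kelley and Meka [12] showed that such a subset of $[N]$ has size at most $N\exp(-c(\log N)^{1/12})$, and Raghavan [13] improved the exponent to $1/6-o(1)$. For Erdős's function we therefore have
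$$\exp\big((\log N)^{1/6-o(1)}\big)\le h(N)\le\exp\big((\log N)^{3/4+o(1)}\big).$$

### The idea

Following Behrend, we work in a high-dimensional grid and include $|x|^2$ in the colour of $x$. Two monochromatic pairs on a line must then be concentric: there is an outer pair $x,x'$ and an inner pair $y,y'$.

To separate $y$ from $y'$, it suffices for the colour of $y$ to record its images under a few linear maps of small rank, one of which does not annihilate the direction of the line. No fixed short list of maps works for all directions. But $y$ could choose a suitable map if it knew the approximate values of certain quadratic forms at $x$.

The main new ingredient, Lemma 4, supplies this information. It shows that a coincidence of colours at $x$ and $x'$ can be used to send a message from $x$ to $y$. The point $x$ encodes its message by choosing a ball that contains it from a random family of balls. The colouring forces $x'$ to choose the same ball. By convexity, $y$ then lies unusually deep inside this ball. Each point lies that deep in only a few balls of the family, so $y$ determines the message up to a short list.

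Several ingredients are borrowed. Random coverings by balls are standard in metric embedding theory [4]. Lemma 5 is a weak form of a Kashin-type embedding [11]. The logarithmic labels in Lemma 7 are similar to labels used in [15]. The passage from colourings to sets follows [7], with a random dilation added. Our use of lists was suggested by the symmetric alternation protocols of [3, 14]. We prove everything needed for Theorems 1 and 3, apart from standard inequalities.

**Notation.** Logarithms are natural unless a base is shown. We write $[M]_0=\{0,\dots,M-1\}$. The norm $|\cdot|$ is Euclidean, and $B(x,\rho)$ is a closed ball. In Sections 2–4, $k\ge4$ is fixed and implied constants may depend on $k$.

## 2. The list lemma

A *nested quadruple* in $\mathbb R^D$ is a quadruple
$$(x,y,y',x')=(z-u,\ z-\theta u,\ z+\theta u,\ z+u),\qquad u\ne0,\quad 0<\theta\le1-1/k .$$
It has *scale $t$* if $t\le|u|<2t$. Note that $1-\theta^2\ge1/k$.

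**Lemma 4.** *Let $X\subset\mathbb R^D$ be finite and nonempty, and put $L=\log(4|X|)$. Let $t>0$ and $0<m<D/2$. Let $\mu:X\to Z$ be any map to a set with $|Z|\le e^m$.*

*Then there are a colouring $\chi$ of $X$ with at most $4L\exp(m+6\sqrt{kmD})$ colours, and sets $\mathcal L(y)\subseteq Z$ of size at most $8L$ for $y\in X$, with the following property. For every nested quadruple $(x,y,y',x')$ in $X$ of scale $t$,*
$$\chi(x)=\chi(x')\quad\Longrightarrow\quad\mu(x)\in\mathcal L(y).$$

*Proof.* Define radii $0<\rho_0<\rho<\rho_1$ by
$$\rho^2=\frac{Dt^2}{2km},\qquad \rho_0^2=\rho^2-\frac{t^2}{k},\qquad \rho_1=\rho+4t.$$
Then
$$(\rho_0/\rho)^D=(1-2m/D)^{D/2}\le e^{-m}$$
and
$$\kappa:=(\rho_1/\rho)^D\le e^{4tD/\rho}\le e^{6\sqrt{kmD}}.$$
Put $Q=\lceil e\kappa L\rceil$. Since $\kappa L>1$, we have $Q\le4\kappa L$.

For each $(\zeta,a)\in Z\times[Q]$, take an independent Poisson point process $\Pi_{\zeta,a}$ on $\mathbb R^D$ with intensity $1/\operatorname{vol}B(0,\rho_1)$.

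Call $a\in[Q]$ *good for* $x\in X$ if $\Pi_{\mu(x),a}$ has exactly one point in $B(x,\rho_1)$, and that point lies in $B(x,\rho)$. This has probability $1/(e\kappa)$, independently for different $a$. So the probability that no $a$ is good for $x$ is at most $e^{-Q/(e\kappa)}\le e^{-L}$.

For $y\in X$, let $Y(y)$ be the total number of points of all the processes in $B(y,\rho_0)$. This is a Poisson variable with mean
$$|Z|\,Q\,(\rho_0/\rho_1)^D\le Q/\kappa\le4L.$$
Hence
$$\mathbb P(Y(y)\ge8L)\le e^{-8L}\,\mathbb E e^{Y(y)}\le e^{-8L+4(e-1)L}\le e^{-L}.$$

Since $2|X|e^{-L}=1/2$, we can fix an outcome in which every $x\in X$ has a good index $a(x)$ and every $y\in X$ has $Y(y)<8L$. Define
$$\chi(x)=(\mu(x),a(x)),\qquad \mathcal L(y)=\{\zeta:\ \Pi_{\zeta,a}\cap B(y,\rho_0)\ne\emptyset\text{ for some }a\}.$$
There are at most $|Z|Q$ colours, and $|\mathcal L(y)|\le Y(y)$. This gives both size bounds.

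Now take a nested quadruple of scale $t$ with $\chi(x)=\chi(x')=(\zeta,a)$. There are points $o,o'\in\Pi_{\zeta,a}$ with $|x-o|\le\rho$ and $|x'-o'|\le\rho$. Since $|x-x'|<4t$, both lie in $B(x,\rho_1)$. As $a$ is good for $x$, it follows that $o=o'$. Therefore
$$|y-o|^2=\frac{1+\theta}2|x-o|^2+\frac{1-\theta}2|x'-o|^2-(1-\theta^2)|u|^2\le\rho^2-\frac{t^2}k=\rho_0^2 .$$
Thus $\mu(x)=\zeta\in\mathcal L(y)$. ∎

## 3. Colouring a grid

We first choose the linear maps.

**Lemma 5.** *For $n\ge2$ there are $J=O(n\log n)$ vectors $g_1,\dots,g_J\in\{\pm1\}^n$ such that every $w\in\mathbb R^n$ satisfies $|\langle w,g_j\rangle|\ge|w|/4$ for at least $J/12$ indices $j$.*

*Proof.* Choose the $g_j$ independently and uniformly. For a fixed unit vector $w$, the variable $\langle w,g_j\rangle$ has second moment $1$ and fourth moment at most $3$. The Paley–Zygmund inequality gives
$$\mathbb P(|\langle w,g_j\rangle|\ge1/2)\ge3/16>1/6.$$
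By Hoeffding's inequality, the probability that $|\langle w,g_j\rangle|\ge1/2$ holds for fewer than $J/12$ indices is at most $e^{-J/72}$.

The unit sphere has a $1/(4\sqrt n)$-net of size at most $(9\sqrt n)^n$. Take $J=\lfloor72n\log(9\sqrt n)\rfloor+1$. By the union bound, some choice of the $g_j$ works for every point of the net. Replacing a unit vector by its nearest net point changes each inner product by at most $1/4$, since $|g_j|=\sqrt n$. ∎

Let $n$ be a sufficiently large integer, and put
$$M=2^n,\qquad D=n^3,\qquad X=[M]_0^D.$$
Thus $|X|=2^{n^4}$.

**Proposition 6.** *The grid $X$ has an almost rainbow colouring with $\exp(O(n^3\log n))$ colours.*

*Proof.* Regard the elements of $\mathbb R^D$ as matrices with $n^2$ rows and $n$ columns. Take $g_1,\dots,g_J$ from Lemma 5, so that $xg_j\in\mathbb R^{n^2}$, and put
$$q_j(x)=|xg_j|^2 .$$
Every $u\in\mathbb R^D$ has a row of norm at least $|u|/n$. Cauchy–Schwarz, and Lemma 5 applied to that row, give
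$$|ug_j|^2\le n|u|^2\ \text{ for all } j,\qquad |ug_j|^2\ge\frac{|u|^2}{16n^2}\ \text{ for at least } J/12\text{ indices } j. \tag{3}$$

**Step 1: the messages.** Let $T=\{1,2,4,\dots,2^{2n}\}$ and $P=64kn^3+1$. For $t\in T$, put $\sigma_t=t^2/(16kn^2)$ and define
$$\mu_t:X\to\mathbb Z_P^J,\qquad \mu_t(x)_j=\lfloor q_j(x)/\sigma_t\rfloor \bmod P .$$
Let $m=J\log P=O(n\log^2n)$, which is less than $D/2$ for large $n$. Apply Lemma 4 to $\mu_t$ at scale $t$. We obtain a colouring $\chi_t$ with $\exp(O(n^2\log n))$ colours, and lists $\mathcal L_t(y)\subseteq\mathbb Z_P^J$ of size $O(n^4)$.

**Step 2: the indices chosen by a point.** For $y\in X$, consider the sets
$$\{j\in[J]:\ \zeta_j\ne\mu_t(y)_j\},\qquad t\in T,\ \zeta\in\mathcal L_t(y).$$
Let $\mathcal F(y)$ consist of those that have size at least $J/12$. Then $|\mathcal F(y)|=O(n^5)$, which is at most $n^6$ for large $n$.

A sequence of $b=\lceil73\log n\rceil$ independent uniform elements of $[J]$ misses a given member of $\mathcal F(y)$ with probability at most $e^{-b/12}<n^{-6}$. So we can fix indices $j_1(y),\dots,j_b(y)$ such that every member of $\mathcal F(y)$ contains at least one of them.

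**Step 3: the colouring.** The colour of $x\in X$ consists of the following data:

- (a) the integers $|x|^2$ and $q_1(x),\dots,q_J(x)$;
- (b) the colours $\chi_t(x)$ for all $t\in T$;
- (c) the indices $j_1(x),\dots,j_b(x)$ and the vectors $xg_{j_1(x)},\dots,xg_{j_b(x)}$.

Each integer in (a) lies in $[0,n^4M^2)$, so (a) takes $\exp(O(n^2\log n))$ values. Since $|T|=2n+1$, part (b) takes $\exp(O(n^3\log n))$ values. Each vector in (c) has $n^2$ integer entries of absolute value less than $nM$. So (c) takes at most $\big(J(2nM)^{n^2}\big)^b=\exp(O(n^3\log n))$ values. The number of colours is therefore as claimed.

**Step 4: verification.** Suppose that a progression $x_i=x_0+id$ in $X$, with $0\le i<k$ and $d\neq0$, contains two distinct monochromatic pairs.

The function $i\mapsto|x_0+id|^2$ is a quadratic with positive leading coefficient. By (a), both pairs of indices are symmetric about its vertex. They therefore have the form $\{i_1,i_4\}$ and $\{i_2,i_3\}$, where $i_1<i_2<i_3<i_4$ and $i_1+i_4=i_2+i_3$. Hence
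$$(x,y,y',x'):=(x_{i_1},x_{i_2},x_{i_3},x_{i_4})$$
is a nested quadruple, with $u=(i_4-i_1)d/2$ and $\theta=(i_3-i_2)/(i_4-i_1)$. Since $1\le|u|\le M\sqrt D\le2^{2n}$, it has scale $t$ for some $t\in T$.

By the parallelogram law,
$$q_j(x)+q_j(x')-q_j(y)-q_j(y')=2(1-\theta^2)|ug_j|^2.$$
By (a) we have $q_j(x)=q_j(x')$ and $q_j(y)=q_j(y')$. Hence
$$q_j(x)-q_j(y)=(1-\theta^2)|ug_j|^2. \tag{4}$$
By (3), this difference lies in $[0,64kn^3\sigma_t]$ for every $j$, and it is at least $\sigma_t$ for at least $J/12$ indices $j$. For those indices,
$$1\le\lfloor q_j(x)/\sigma_t\rfloor-\lfloor q_j(y)/\sigma_t\rfloor\le P-1.$$
So the set
$$\Delta=\{j:\ \mu_t(x)_j\ne\mu_t(y)_j\}$$
has size at least $J/12$. By (4), every $j\in\Delta$ satisfies $ug_j\ne0$.

By (b) we have $\chi_t(x)=\chi_t(x')$, so Lemma 4 gives $\mu_t(x)\in\mathcal L_t(y)$. Thus $\Delta\in\mathcal F(y)$, and some $j\in\{j_1(y),\dots,j_b(y)\}$ belongs to $\Delta$.

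Finally, $y$ and $y'$ have the same data (c), so $yg_j=y'g_j$ for this $j$. But $(y'-y)g_j=2\theta\,ug_j\ne0$, a contradiction. ∎

## 4. Intervals and cyclic groups

The next lemma deals with carries. Given integers $H\ge1$ and $R\ge2$, call $a\in[H]_0$ *interior* if $\min(a+1,H-a)\ge H/R$. At most $2H/R$ elements are not interior. If $R\ge H$, every element is interior.

**Lemma 7.** *There is a map $\tau_{H,R}$ on $[H]_0$, taking $O(\log^2R)$ values, with the following property. Suppose that $a,a'$ are interior, $\tau_{H,R}(a)=\tau_{H,R}(a')$, and $0\le i<j<k$. Then there is a possibly trivial $k$-AP $z_0,\dots,z_{k-1}$ in $[H]_0$ with $z_i=a$ and $z_j=a'$.*

*Proof.* Let $\beta=1+1/k$. Give each interior $a$ the label
$$\big(a\bmod k!,\ \lfloor\log_\beta(a+1)\rfloor,\ \lfloor\log_\beta(H-a)\rfloor\big),$$
and give all other elements one further label. For interior $a$, both $a+1$ and $H-a$ lie in $[H/R,H]$. So there are $O(\log^2R)$ labels.

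Suppose that interior elements $a,a'$ have the same label. The first entry shows that $d=(a'-a)/(j-i)$ is an integer. The other two entries show that
$$k|a'-a|<\min(a+1,H-a).$$
So the integers $z_l=a+(l-i)d$ satisfy $-1<z_l<H$ for $0\le l<k$. ∎

**Proof of Theorem 3.** Let $n=\lceil(\log_2N)^{1/4}\rceil$, and let $M,D,X$ be as in Section 3. Since $M^D\ge N$, it suffices to colour $[M^D]_0$.

Let $\phi:[M^D]_0\to X$ send an integer to its vector of base-$M$ digits. Colour $v$ by the colour of $\phi(v)$ from Proposition 6, together with the label $\tau_{M,M}$ of each digit of $v$. The labels take $(O(n^2))^{D}$ values in total. So the number of colours is $\exp(O(n^3\log n))$, as required.

Let $v_0,\dots,v_{k-1}$ be a nontrivial $k$-AP. If its colours are distinct there is nothing to prove, so suppose that $v_i$ and $v_j$ have the same colour, where $i<j$. Applying Lemma 7 to each digit gives a $k$-AP $z_0,\dots,z_{k-1}$ in $X$ with $z_i=\phi(v_i)$ and $z_j=\phi(v_j)$.

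The map $\phi^{-1}$ is the restriction of a linear map. So $(\phi^{-1}(z_l))_l$ is an integer progression that agrees with $(v_l)_l$ in two positions, and hence in all positions. Thus $(\phi(v_l))_l$ is a nontrivial $k$-AP in $X$. By Proposition 6 it receives at least $k-1$ colours. ∎

**Lemma 8.** *Let $R\ge2$, and suppose that $[R]_0$ has an almost rainbow colouring $\gamma$ with $r$ colours. Then for every prime $p>k$ there is a colouring $\psi$ of $\mathbb Z_p$ with $O(r\log^4R)$ colours that has the following property. There are at most $8kp^2/R$ pairs $(x,d)$ with $d\ne0$ for which $x,x+d,\dots,x+(k-1)d$ contains two distinct monochromatic pairs.*

*Proof.* Put $H=\lceil p/R\rceil$ and $G=\lceil p/H\rceil$. Then $G\le R$ and $p\le GH<p+H$. Identify $\mathbb Z_p$ with $[p]_0$, and write
$$x=a(x)H+e(x),\qquad a(x)\in[G]_0,\quad e(x)\in[H]_0.$$
Define
$$\psi(x)=\big(\gamma(a(x)),\ \tau_{G,R}(a(x)),\ \tau_{H,R}(e(x))\big).$$
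Call $x$ *exceptional* if $e(x)$ is not interior in $[H]_0$, or if $x+p<GH$. There are at most $G\cdot 2H/R+H\le3H$ exceptional elements.

Let $x_0,\dots,x_{k-1}$ be a nontrivial progression in $\mathbb Z_p$ with no exceptional term and with two distinct monochromatic pairs. We claim that $a(x_0)=a(x_1)$.

Let $\{x_i,x_j\}$ be one of the pairs. Lemma 7 gives progressions $(a_l)$ in $[G]_0$ and $(e_l)$ in $[H]_0$ such that the integer progression $y_l=a_lH+e_l$ has $y_i=x_i$ and $y_j=x_j$. Since $j-i$ is invertible modulo $p$, we have $y_l\equiv x_l \pmod p$ for all $l$. Also $0\le y_l<GH\le x_l+p$, so $y_l=x_l$. Hence $a(x_l)=a_l$. This progression in $[R]_0$ has two pairs of positions that are monochromatic under $\gamma$, so it is trivial. This proves the claim.

If $R\ge p$, then $H=1$, no element is exceptional, and $a(x)=x$. The claim then shows that there are no pairs $(x,d)$ to count.

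If $R<p$, then $H\le2p/R$. At most $3kHp$ pairs $(x,d)$ give a progression with an exceptional term, and at most $Hp$ pairs satisfy $a(x)=a(x+d)$. The total is at most $4kHp\le8kp^2/R$. ∎

## 5. Uniform sets

**Proof of Theorem 1.** Constants in this proof may depend on $a_1,\dots,a_k$. By a change of variable we may assume $a_1=0$. Put $K=a_k+1\ge k$ and $s=k-2\ge2$. If $p\le K$ or $\alpha p<1$, then $A=\emptyset$ works for a suitable $C$. So assume $p>K$ and $\ell:=\lfloor\alpha p\rfloor\ge1$.

Any $k-1$ columns of the $(k-1)\times k$ Vandermonde matrix $(a_i^j)_{0\le j\le s,\,1\le i\le k}$ are linearly independent. Its kernel therefore contains a vector of nonzero integers $\lambda_1,\dots,\lambda_k$. These satisfy the polynomial identity
$$\sum_{i=1}^k\lambda_i(x+a_id)^s=0. \tag{5}$$
Put $S=\sum_i|\lambda_i|$.

**Step 1: parameters.** Let $n$ be large and put $R=2^{n^4}$. Apply Theorem 3 and Lemma 8 with $K$ in place of $k$. They give a colouring $\psi:\mathbb Z_p\to[r]$ with $r\le\exp(O(n^3\log n))$. Under $\psi$, at most $8Kp^2/R$ pairs $(x,d)$ with $d\ne0$ give a $K$-AP with two distinct monochromatic pairs.

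Put $W=r^k+1$. Then $S^2W\le\exp(C_1n^3\log n)$ for a constant $C_1$. Choose $n$ to be the largest integer with $C_1n^3\log n\le\log(1/\alpha)$. If $\alpha_0$ is small enough, then $n$ is sufficiently large, and
$$S^2W\ell\le p,\qquad n\ge c_1\Big(\frac{\log(1/\alpha)}{\log\log(1/\alpha)}\Big)^{1/3} \tag{6}$$
for a constant $c_1>0$.

**Step 2: the set.** There is a map $w:[r]\to[W]_0$ such that
$$\sum_i\lambda_iw(\gamma_i)\ne0\quad\text{whenever some colour occurs exactly once in }(\gamma_1,\dots,\gamma_k)\in[r]^k. \tag{7}$$
Indeed, for uniformly random $w$, each such sum vanishes with probability at most $1/W$, and there are fewer than $W$ tuples.

Put $b(x)=S\ell\,w(\psi(x))$ and $B=[\ell]_0\subseteq\mathbb Z_p$. For $\xi\in\mathbb Z_p$ define
$$A_\xi=\{x\in\mathbb Z_p:\ \xi x^s-b(x)\in B\}.$$

**Step 3: every $A_\xi$ satisfies (2).** Suppose that $d\ne0$ and $x_i=x+a_id\in A_\xi$ for all $i$. Write $\xi x_i^s\equiv b(x_i)+e_i \pmod p$ with $0\le e_i<\ell$. By (5),
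$$S\ell\sum_i\lambda_iw(\psi(x_i))+\sum_i\lambda_ie_i\equiv0\pmod p.$$
Since $0\le b(x_i)+e_i<S\ell W$, the left side has absolute value less than $S^2\ell W\le p$. It is therefore zero as an integer. As $|\sum_i\lambda_ie_i|<S\ell$, it follows that $\sum_i\lambda_iw(\psi(x_i))=0$.

By (7), no colour occurs exactly once among $\psi(x_1),\dots,\psi(x_k)$. Since $k\ge4$, the progression $x,x+d,\dots,x+(K-1)d$ contains two distinct monochromatic pairs. The number of such $(x,d)$ is at most $8Kp^22^{-n^4}$. Together with (6), this gives (2).

**Step 4: some $A_\xi$ satisfies (1).** Write $e_p(v)=e^{2\pi iv/p}$ and $\widehat{1_B}(\eta)=\mathbb E_v1_B(v)e_p(-\eta v)$. Fourier inversion gives
$$1_{A_\xi}(x)-\frac\ell p=\sum_{\eta\ne0}\widehat{1_B}(\eta)\,f_{\xi,\eta}(x),\qquad f_{\xi,\eta}(x)=e_p\big(\eta\xi x^s-\eta b(x)\big).$$
Since $B$ is an interval, $\sum_\eta|\widehat{1_B}(\eta)|=O(\log p)$.

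The $s$-fold difference of $x^s$ in directions $h_1,\dots,h_s$ is $s!\,h_1\cdots h_s$. Hence
$$\|f_{\xi,\eta}\|_{U^s}^{2^s}=\mathbb E_{x,h}\ \Omega_\eta(x,h)\,e_p\big((-1)^ss!\,\eta\xi h_1\cdots h_s\big),$$
where $|\Omega_\eta|=1$ and $\Omega_\eta$ does not depend on $\xi$.

Let $\eta\ne0$. Since $p>s$, averaging over $\xi\in\mathbb Z_p$ removes every term with $h_1\cdots h_s\ne0$. So $\mathbb E_\xi\|f_{\xi,\eta}\|_{U^s}^{2^s}\le s/p$. The triangle inequality for the $U^s$ norm and Jensen's inequality now give
$$\mathbb E_\xi\Big\|1_{A_\xi}-\frac\ell p\Big\|_{U^s}\le (s/p)^{1/2^s}\sum_{\eta\ne0}|\widehat{1_B}(\eta)|=O\big(p^{-1/2^s}\log p\big).$$
Since $|\alpha-\ell/p|\le1/p$, some $A_\xi$ satisfies (1). ∎

**Proof of Corollary 2.** Apply Theorem 1 with $a_i=i-1$ and
$$\alpha=\exp\big(-C_2(\log p)^{3/4}\log\log p\big),$$
where $cC_2^{4/3}=3$. For large $p$ we have $\log\log(1/\alpha)\le\log\log p$, so the right side of (2) is at most $1/p$. Thus $A$ contains no nontrivial $k$-AP.

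Also $\big||A|/p-\alpha\big|\le\|1_A-\alpha\|_{U^{k-2}}$. By (1) this is $o(\alpha)$, because $\alpha=p^{-o(1)}$. The size bound follows, and the uniformity bound follows from (1) and the triangle inequality. ∎

## 6. Remaining questions

We do not know whether the exponents $4/3$ in Theorem 1 and $3/4$ in Theorem 3 are optimal for four-term progressions. Bounds of Behrend's strength would have exponents $2$ and $1/2$. For the patterns treated in [7], the exponent $2$ is already known at fixed density. An exponent below $1/2$ in Theorem 3 would improve the exponent in Behrend's construction.

Lemma 4 relies on Euclidean convexity, so our argument does not address the analogue of Ruzsa's question in $\mathbb F_q^n$ with $q$ fixed.

## References

1. F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, *Proc. Nat. Acad. Sci. USA* 32 (1946), 331–332.
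2. P. Candela and O. Sisask, Convergence results for systems of linear forms on cyclic groups, and periodic nilsequences, arXiv:1212.3681.
3. R. Canetti, More on BPP and the polynomial-time hierarchy, *Inform. Process. Lett.* 57 (1996).
4. M. Charikar, C. Chekuri, A. Goel, S. Guha and S. Plotkin, Approximating a finite metric by a small number of tree metrics, *Proc. FOCS* 1998.
5. E. Croot, The minimal number of three-term arithmetic progressions modulo a prime converges to a limit, *Canad. Math. Bull.* 51 (2008).
6. E. Croot and V. F. Lev, Open problems in additive combinatorics, in *Additive Combinatorics*, CRM Proc. Lecture Notes 43, AMS, 2007.
7. M. Deng, J. Tidor and Y. Zhao, Uniform sets with few progressions via colorings, arXiv:2307.06914.
8. P. Erdős, Problem 160 in T. F. Bloom's collection *Erdős Problems*, erdosproblems.com/160.
9. W. T. Gowers, A new proof of Szemerédi's theorem, *Geom. Funct. Anal.* 11 (2001), 465–588.
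10. W. T. Gowers, A uniform set with fewer than expected arithmetic progressions of length 4, *Acta Math. Hungar.* 161 (2020).
11. B. S. Kashin, Diameters of some finite-dimensional sets and classes of smooth functions, *Izv. Akad. Nauk SSSR Ser. Mat.* 41 (1977).
12. Z. Kelley and R. Meka, Strong bounds for 3-progressions, *Proc. FOCS* 2023, 933–973.
13. R. Raghavan, Improved bounds for 3-progressions, arXiv:2603.27045.
14. A. Russell and R. Sundaram, Symmetric alternation captures BPP, *Comput. Complexity* 7 (1998).
15. R. Shi and Y. Dong, An improved upper bound for colorings without symmetrically colored $k$-term arithmetic progressions, arXiv:2607.20752.
16. J. Wolf, The minimum number of monochromatic 4-term progressions in $\mathbb Z_p$, *J. Comb.* 1 (2010).
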